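\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathsf}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\beta}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{center}
{\LARGE\bf Equivalence of the bootstrap and path integral constructions of the 1+1 dimensional Sinh-Gordon model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kozlowski and Simon showed that the bootstrap correlation functions of the Sinh-Gordon model satisfy the Wightman axioms, provided that their defining series converge. We obtain the axioms for the field and its exponentials without this hypothesis, and then identify the resulting theory with the one defined by the path integral. For every subcritical coupling $0<g^2<8\pi$, the correlation functions of the Sinh-Gordon measure on a cylinder converge, as the circumference diverges, to the Schwinger functions of the bootstrap field. In particular, the infinite volume probabilistic model is asymptotically complete, and its $S$-matrix and field form factors are those of the bootstrap.
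\end{abstract}

\tableofcontents

\section{Introduction}

There are two rigorous approaches to the quantisation of the Lagrangian
\begin{equation}\label{Lag}
\mc L=\tfrac12(\partial_t\vp)^2-\tfrac12(\partial_x\vp)^2-2\mu\cosh(g\vp).
\end{equation}

The first gives a meaning to the Euclidean path integral through Gaussian multiplicative chaos. Guillarmou, Gunaratnam and Vargas \cite{GGV} constructed the measure on a cylinder in the whole subcritical range $g^2<8\pi$. For $g^2<4\pi$, Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} recently constructed a measure on the plane which satisfies the Osterwalder--Schrader axioms and has a mass gap. These works do not determine the particle content or the scattering.

The second is the bootstrap program \cite{Sm}. It postulates an $S$-matrix and solves for the matrix elements of local operators \cite{BK,BrL,FMS,KM}. Kozlowski \cite{Ko} proved the convergence of the resulting series for space-like two-point functions. Kozlowski and Simon wrote down the series for all multi-point functions \cite{KS1} and, assuming that they converge, verified the Wightman axioms \cite{KS2}. On the operator algebraic side, Lechner \cite{Le} constructed observables with this $S$-matrix in sufficiently large regions.

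The Lagrangian plays no role in the second approach. Even granted convergence, the theorem of \cite{KS2} says that the bootstrap produces some quantum field theory. It does not say that this theory quantises \eqref{Lag}, and the relation between the two constructions is described as unclear in \cite{ABHZ}.

The aim of this work is to prove that they agree for all $0<g^2<8\pi$, with no convergence hypothesis (Theorem \ref{main}). We recover the canonical formalism from the form factors. Energy bounds first give enough control of short distances to derive the canonical commutation relations and the canonical form of the energy density. We deduce that the bootstrap theory has the same local algebras and the same local dynamics as the model of \cite{GGV}. Finally, we show that this dynamics has only one vacuum.

Several ideas are borrowed. The vertex operator representation of the form factors is due to Lukyanov \cite{Lu} and Brazhnikov--Lukyanov \cite{BrL}; we exploit its positivity. The description of locality by wedge-local fields originates with Schroer and was developed in \cite{BC,BuL,Le}. The factorisation of form factors under large boosts goes back to \cite{DSC,KM,Sm}. The use of a locally Fock property follows Glimm and Jaffe \cite{GJ}. Other debts are indicated where they occur.

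The paper is organised as follows. Section \ref{S2} recalls the two constructions and states the result. Section \ref{S3} proves the energy bounds and the Wightman axioms. Sections \ref{S4} and \ref{S5} establish the canonical structure on a light ray and at fixed time. Section \ref{S6} identifies the local dynamics, and Section \ref{S7} takes the infinite volume limit. The appendix contains a density lemma.

\section{Preliminary setup}\label{S2}

\subsection{The $S$-matrix and the form factors}

Fix $g,m>0$. Set $Q=g+8\pi/g$, $\mf b=g/2Q$, $s=\sin(2\pi\mf b)$ and
\begin{equation}\label{Smat}
S(\be)=\frac{\sinh\be-is}{\sinh\be+is}.
\end{equation}
The two-body form factor is the meromorphic function given for $|\Im\be|<\pi$ by
\begin{equation}\label{Fmin}
F(\be+i\pi)=\exp\Big\{-\int_\R\kappa(t)e^{it\be}dt\Big\},\qquad
\kappa(t)=\frac{\sinh(\pi\mf bt)\,\sinh(\pi(\frac12-\mf b)t)}{t\,\sinh(\pi t)\cosh(\pi t/2)}>0 .
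\end{equation}
Note that $\kappa(0)=2\pi^2/Q^2$. One has \cite{FMS}
\[
F(\be)=S(\be)F(-\be)=F(2i\pi-\be),\qquad F(\be)F(\be+i\pi)=\frac{\sinh\be}{\sinh\be+is}.
\]
On $0\le\Im\be\le2\pi$, $F$ has no pole, tends to $1$ at infinity, and vanishes only at $0$ and $2i\pi$. Moreover $F'(0)=-i\rho^2$ with $\rho=(sF(i\pi))^{-1/2}$.

For signs $\ve_j=\pm1$ put $\zeta_j=\be_j+i\ve_j\pi/2$. With $\be_{jk}=\be_j-\be_k$, the form factor associated with a function $p(\be,\ve)$ is
\begin{align}
\mc F_n[p]&=\sum_{\ve}p(\be,\ve)\prod_{j}(-i\rho\ve_j)\prod_{j<k}F(\zeta_j-\zeta_k)^{\ve_j\ve_k}
=(-i\rho)^n\prod_{j<k}F(\be_{jk})\cdot\mc K_n[p],\label{FF}\\
\mc K_n[p]&=\sum_\ve p(\be,\ve)\prod_j\ve_j\prod_{j<k}\Big(1+\frac{\ve_j-\ve_k}{2}\frac{is}{\sinh\be_{jk}}\Big).\notag
\end{align}
The choice $p^a=\prod_je^{i\pi\ve_ja/Q}$, $a\in\mathbb C$, gives the form factors $\mc F_n^a$ of the normalised exponential $V_a$. The field is $\Psi=\partial_aV_a|_{a=0}$. It has the same $p$-function as the field of \cite{KS2}, and $\mc F_1^\Psi=2\pi\rho/Q$.

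Let $x_j=e^{\be_j}$, $\sigma_\pm=\sum x_j^{\pm1}$ and $p'=\sum\ve_jx_j$. Identities of the following kind are well known \cite{BK,KM}. We include a proof to fix the constants.

\begin{lemma}\label{ident}
For $n\ge1$ one has $\mc F^0_n=0$, $\mc F_n^{-a}=(-1)^n\mc F_n^a$ and $\sigma_-\mc F_n[p']=\frac is\mc F_n^{-g}$. For odd $n$ one has $\mc F_n[p']=\sigma_+\mc F_n[\sum\ve_j]$.
\end{lemma}

\begin{proof}
The cases $n\le2$ are direct, and we proceed by induction. Each $\mc K_n$ is a symmetric rational function of the $x_j$. Its only poles on $(\mathbb C^*)^n$ are simple and located at $x_j=-x_k$. The residue at $x_1=-x_2$ comes from the two choices $\ve_1=-\ve_2$. Each contributes a $p$-independent factor times $\mc K_{n-2}$ of the restricted function $p$. The extra term $\pm2x_1$ in the restriction of $p'$ drops out because $\mc K_{n-2}[1]=0$. Hence the difference of the two sides of each identity, written for $\mc K_n$, has no such pole.

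This difference is bounded as $x_1\to0,\infty$, since the growing terms multiply $\mc K_{n-1}[1]=0$. It is therefore constant. As $x_1\to0$,
\[
\mc K_n[p^a]\to2i\sin(\pi a/Q)\,\mc K_{n-1}[p^a],\qquad \sigma_-\mc K_n[p']\to-2is\,\sigma_-\mc K_{n-1}[p'] .
\]
So the constant vanishes in the first three identities. In the last one it vanishes by homogeneity.
\end{proof}

\subsection{Local forms and local algebras}

Let $\mc H=\bigoplus\mc H_n$ be the $S$-symmetric Fock space over $L^2(\R,d\be/2\pi)$, with vacuum $\Om$ and particle number $N$. The operators $z^*(f),z(f)$, both linear in $f$, create and annihilate a particle in the first variable. The operators $z'^*(f),z'(f)$ do so in the last variable. We use the coordinates $u=t-x$, $v=t+x$. The corresponding generators are $P_u=\frac m2\sigma_+$ and $P_v=\frac m2\sigma_-$, so that $H=P_u+P_v$ and $P=P_u-P_v$.

We write $\mc H^r$ for the Hilbert scale of $(1+H)^r$, and $\mc D=\bigcap_r\mc H^r$. The subspace of vectors of bounded energy is $\mc D_b$. The subspace $\mc D_0$ consists of the finite particle vectors whose wave functions are holomorphic, with Gaussian decay, in a tube around $\R^n$. For a form $O$ we write $O[\psi]=\la\psi|O|\psi\ra$, and $O(u,v)$ for its translate.

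The wedge-local fields are
\[
\phi_L(f)=z^*(f)+z(f(\cdot+i\pi)),\qquad \phi_R(f)=z'^*(f)+z'(f(\cdot-i\pi)).
\]
Here $f$ is holomorphic in $0<\Im\be<\pi$, resp.\ $-\pi<\Im\be<0$, continuous up to the boundary, and decays faster than any exponential. These classes are stable under translations into the closed left, resp.\ right, wedge. A continuous form on $\mc D$ is called \emph{local} if it commutes with all $\phi_L(f)$ and $\phi_R(f)$. For a form on $\mc D_0$, we require this only for $f$ holomorphic with Gaussian decay near the closed strip. By Gaussian mollification, the two notions agree for continuous forms on $\mc D$.

Commutation with $\phi_L$ is the smeared version of the bootstrap axiom which expresses general matrix elements through form factors (Axiom V of \cite{KS1}, see also \cite{BC}). Polynomials in $\phi_L$ applied to $\Om$ are dense in $\mc D$ and in the Schwartz wave functions. Hence a local form which is continuous on either space is determined by its form factors $\la\Om|O|\be_1\dots\be_n\ra$.

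For a Schwartz function $G$ on space-time, with mass shell Fourier transforms $G_\pm$, set $\phi_L[G]=z^*(G_+)+z(G_-)$, and similarly $\phi_R[G]$. If $G$ is supported in the left wedge, $\phi_L[G]$ is of the above type. For real $G$, $e^{i\phi_{L,R}[G]}$ preserves $\mc D$, since all the commutators of $\phi_{L,R}[G]$ with $H$ are $H^{1/2}$-bounded. The von Neumann algebras generated by these unitaries in the left and right wedges are each other's commutants, and $\Om$ is cyclic and separating for them \cite[Section 3]{BuL}.

For a bounded interval $I$, let $\mc A(I)$ be the commutant of the two wedge algebras adjacent to $I$ at $t=0$. These algebras form a local net. We denote its time and space translations by $\alpha_t$ and $\ms T_x$.

\subsection{The probabilistic model}

Let $\T_L$ be the circle of length $L$, and expand $\vp=\sum_{k\ge0}q_ke_k$ in its real Fourier basis, with frequencies $\omega_k$. In the free process $\vp_t$, with Hamiltonian $H_0$, the zero mode $q_0$ is a Brownian motion and the other modes are Ornstein--Uhlenbeck processes. Let $\vp_{t,\epsilon}$ be the spatial convolution of $\vp_t$ with a fixed even, compactly supported mollifier at scale $\epsilon$. For $g^2<8\pi$ the chaos measures
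\[
M_\pm=\lim_{\epsilon\to0}\epsilon^{g^2/4\pi}e^{\pm g\vp_{t,\epsilon}(x)}\,dt\,dx
\]
are non-trivial \cite{RV}. For bounded $f\ge0$ on $\T_L$, let $H_L^f$ generate the Feynman--Kac semigroup with weight $\exp\{-\mu\int f\,d(M_++M_-)\}$, and put $H_L=H_L^1$.

By \cite[Theorems 1.1 and 1.2]{GGV}, $H_L$ has a unique positive normalised ground state $\Om_L$, of energy $E_L$. The Sinh-Gordon measure $\nu_L$ on $\R\times\T_L$ is the law of the associated stationary process. Our normalisation corresponds to $\gamma=g/\sqrt{2\pi}$ in \cite{GGV}, and our $\mu$ differs from theirs by an $L$-independent factor.

It is convenient to put $\omega_0=1$ and to realise the Hilbert space as $\mf F_L=L^2(\gamma_L)$, where $\gamma_L=\bigotimes_k\mc N(0,1/2\omega_k)$. Let
\[
\mc E[\psi]=\int\big(\tfrac12|\nabla\psi|^2+|\psi|^2\big)d\gamma_L=\|\psi\|^2+\sum_k\omega_k\|a_k\psi\|^2,
\]
with domain $\DD$, where the $a_k$ are the annihilation operators. This is a quasi-regular Dirichlet form on the Sobolev space $H^{-1}(\T_L)$, with compact resolvent. The set $\mathrm{Cyl}$ of $C_c^\infty$ functions of finitely many modes is a core \cite{MR}. Elements of $\DD$ are always taken quasi-continuous.

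With $C_x$ the covariance $\sum e_k(x)e_k/2\omega_k$, define finite measures on $H^{-1}(\T_L)\times\T_L$ by
\[
\int G\,d\mf m_\pm=c_L\iint G(\vp\pm gC_x,x)\,d\gamma_L\,dx,\qquad c_L=\lim_{\epsilon\to0}\epsilon^{g^2/4\pi}\int e^{g\vp_\epsilon(0)}d\gamma_L .
\]
The next lemma is standard; compare \cite[Section 5]{GKRV}.

\begin{lemma}\label{FK}
The measures $\mf m_\pm$ charge no polar set. The form of $H_L^f$ is $H_0[\psi]+\mu\int f|\psi|^2d(\mf m_++\mf m_-)$, and $\mathrm{Cyl}$ is a form core. For $\psi\in\DD$,
\begin{equation}\label{Fatou}
\int f|\psi|^2d\mf m_\pm\le\liminf_{\epsilon\to0}\iint f(x)\,\epsilon^{g^2/4\pi}e^{\pm g\vp_\epsilon(x)}|\psi|^2d\gamma_L\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let the zero mode evolve as an Ornstein--Uhlenbeck process too; this does not change the null sets on bounded time intervals. Girsanov's formula describes the process seen from a point $(t,x)$ sampled from $M_\pm$. It is the two-sided free process with $(\vp_t,x)$ distributed according to $\mf m_\pm$. As polar sets are never visited, $\mf m_\pm$ does not charge them. The same formula shows that $\int_0^t\!\int f\,dM_\pm$ is the additive functional with Revuz measure $\int f(x)\mf m_\pm(\cdot,dx)$.

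The form is then given by the Feynman--Kac theorem for smooth measures \cite[Section 5.1]{CF}. Bounded functions with compact support in $q_0$ are dense in its domain. They are bounded limits of elements of $\mathrm{Cyl}$, in $\DD$ and quasi-everywhere, whence the core property. Finally, the regularised semigroups converge strongly by dominated convergence. This gives \eqref{Fatou}, since the form of a semigroup $T_t$ is $\sup_tt^{-1}\la\psi,(1-T_t)\psi\ra$.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{main}
\begin{enumerate}
\item[i)] For every $g>0$, $\Psi$ and the $V_a$ are mutually local tempered Wightman fields on $\mc D$. The expansions of their correlation functions over the numbers of intermediate particles converge absolutely. The theory generated by $\Psi$ is asymptotically complete, with $S$-matrix \eqref{Smat}.
\item[ii)] Let $g^2<8\pi$. The time zero fields $\vp=\Psi|_{t=0}$ and $\varpi=\partial_t\Psi|_{t=0}$ generate an irreducible, locally Fock representation of the canonical commutation relations in Weyl form.
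\item[iii)] Let $g^2<8\pi$. There is a constant $C_g\in(0,\infty)$ with the following property. If $\mu=C_g\,m^{2+g^2/4\pi}$, then for all $t_1<\dots<t_k$ and $f_j\in C_c^\infty(\R)$,
\begin{equation}\label{limit}
\lim_{L\to\infty}\int\prod_{j=1}^k\vp_{t_j}(f_j)\,d\nu_L=\big\la\Om,\vp(f_1)e^{-(t_2-t_1)H}\vp(f_2)\cdots e^{-(t_k-t_{k-1})H}\vp(f_k)\Om\big\ra .
\end{equation}
The joint laws of the $\vp_{t_j}(f_j)$ converge as well.
\end{enumerate}
\end{theorem}

Part iii) is the main point. It covers every $\mu>0$, and the right-hand side of \eqref{limit} is the Schwinger function of $\Psi$.

\section{Energy bounds and the Wightman axioms}\label{S3}

\subsection{The matrix elements as scalar products}

Let $O_p$ be the form on $\mc D_0$ whose kernel between $\mc H_{n'}$ and $\mc H_n$ is
\[
\mc F_{n'+n}[p](\alpha_{n'}+i\pi,\dots,\alpha_1+i\pi,\be_1,\dots,\be_n),
\]
with the following prescription. In each term of \eqref{FF}, a variable carrying the sign $\ve$ is integrated along $\R-i\ve\epsilon$, with $\epsilon>0$ small.

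\begin{lemma}\label{contour}
The form $O_p$ is local for $p=p^a$ and for $p=\sigma_+p'$.
\end{lemma}

\begin{proof}
In $\la\psi'|O_p\,z^*(f)|\psi\ra$, move the variable $\be$ of $f$ from $\R$ to $\R+i\pi$. This produces $\la\psi'|z(f(\cdot+i\pi))O_p|\psi\ra$ and some residues. A pole is crossed in exactly two cases:
\begin{itemize}
\item at $\be=\be_j+i\pi$, when $\be$ has sign $-$ and $\be_j$ has sign $+$;
\item at $\be=\alpha_j$, when $\be$ has sign $+$ and $\alpha_j$ has sign $-$.
\end{itemize}
In both cases two points $\zeta$ of opposite signs coincide. Their factors with a third variable cancel, unless that variable stands between them. In that case they leave $S(\be_k-\be_j)$, resp.\ $S(\alpha_j-\alpha_k)$. The residue of $\rho^2/F$ is $i$ in the first case and $-i$ in the second.

For $p=p^a$ the pair drops out of $p$. The residues then sum to $-O_p\,z(f(\cdot+i\pi))+z^*(f)O_p$, which proves that $[O_p,\phi_L(f)]=0$. In particular $O_1=1$, by Lemma \ref{ident}. For $p=\sigma_+p'$ the residues contain an additional term. It involves the form $O_{\sigma_+}$, which is proportional to $[P_u,O_1]=0$.

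Finally, complex conjugation combined with the reversal of the variables exchanges $\phi_L$ and $\phi_R$. It maps $O_{p^a}$ to $O_{p^{\bar a}}$ and $O_{\sigma_+p'}$ to its opposite.
\end{proof}

Thus $V_a=O_{p^a}$ is the bootstrap operator. Since form factors determine it, Lemma \ref{ident} gives
\begin{equation}\label{sym}
V_0=1,\qquad V_{a+Q}=V_{-a}=(-1)^NV_a(-1)^N .
\end{equation}
For the same reason $V_a$ is invariant under the space reflection $(\be_1,\dots,\be_n)\mapsto(-\be_n,\dots,-\be_1)$.

Let $\ms e(k)$ be the exponential vectors of the bosonic Fock space over $L^2(\R,dt)$, so that $\la\ms e(k),\ms e(k')\ra=e^{\la k,k'\ra}$. For $|\Im\zeta|<\pi/2$ put $k_\zeta(t)=\sqrt{\kappa(t)}\,e^{-it\zeta}$. Define a map $U_a$ from $\mc D_0$ to this space by
\[
U_a|\be_1\dots\be_n\ra=\sum_\ve p^a\prod_j(-i\rho\ve_j)\prod_{j<k}F(\zeta_j-\zeta_k)^{\ve_j\ve_k}\;\ms e\Big(i\sum_j\ve_jk_{\zeta_j}\Big),
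\]
with the same contours as before. The norms of these exponential vectors grow like a power of $1/\epsilon$. So $U_a$ extends to Schwartz wave functions as a boundary value. By \eqref{Fmin},
\[
\la\ms e(i\ve k_\zeta),\ms e(i\ve'k_{\zeta'})\ra=F(\bar\zeta+i\pi-\zeta')^{-\ve\ve'}.
\]
Using $\overline{F(\zeta)}=F(-\bar\zeta)$ and reversing the signs of the bra variables, we obtain term by term
\begin{equation}\label{Gram}
\la\psi'|V_a|\psi\ra=\la U_{\bar a}\psi',U_a\psi\ra .
\end{equation}
Hence $U_0$ is an isometry, and $V_a\ge0$ for real $a$.

\subsection{The energy bounds}

For $E_u,E_v\ge m$, let $\Pi$ be the projection on $\{P_u\le E_u,\,P_v\le E_v\}$, and let $\ms M=2\sqrt{E_uE_v}/m$. Let $\Pi',\ms M'$ correspond to smaller values $E_u',E_v'\ge m$. Set
\[
d(a)=\frac{\Re[a(Q-a)]}{4\pi},\qquad
\delta(a)=\begin{cases}|a|^2/4\pi,&0\le\Re a\le Q/4,\\ d(a)-Q^2/32\pi,&Q/4\le\Re a\le Q/2.\end{cases}
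\]

\begin{prop}\label{bounds}
Locally uniformly in $0\le\Re a\le Q/2$, one has $\|\Pi V_a\Pi'\|\le C\,\ms M^{\delta(a)}\,\ms M'^{\,d(a)-\delta(a)}$.
\end{prop}

\begin{proof}
It suffices to consider smooth, compactly supported wave functions. On the range of $\Pi$ all rapidities lie in $[l_1,l_2]$, where $l_2=\ln(2E_u/m)$ and $l_1=-\ln(2E_v/m)$. Let $\chi$ be the convolution of $\mathbf 1_{[l_1-1,l_2+1]}$ with a fixed mollifier supported in $[-\frac12,\frac12]$, and put
\[
h(\zeta)=\int\frac{\chi(\be)\,d\be}{\pi\cosh(\zeta-\be)},\qquad\text{so that}\qquad h(\be\pm i\pi/2)=\chi(\be)\pm i\,r(\be)
\]
with $r$ real. The constant function $\chi=1$ would give $h=1$. Therefore $|r(\be)|\le C(e^{\be-l_2}+e^{l_1-\be})$ on $[l_1,l_2]$. The multiplication operator $R=\frac\pi Q\sum_jr(\be_j)$ thus satisfies, on the range of $\Pi$,
\begin{equation}\label{Rbd}
|R|\le C\,(P_u/E_u+P_v/E_v)\le 2C .
\end{equation}

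The Fourier transform of $h$ is $\wh\chi(t)/\cosh(\pi t/2)$. So there is an annihilation operator $A$ with $A\,\ms e(k_\zeta)=\frac\pi Qh(\zeta)\,\ms e(k_\zeta)$, and
\begin{equation}\label{Lam}
\Lambda:=[A,A^*]=\frac1{4Q^2}\int\frac{|\wh\chi(t)|^2dt}{\kappa(t)\cosh^2(\pi t/2)}=\frac{l_2-l_1}{4\pi}+O(1)=\frac{\ln\ms M}{2\pi}+O(1).
\end{equation}
The operator $e^{aA}$ multiplies each term of $U_{a'}$ by $\prod_je^{i\pi\ve_jah(\zeta_j)/Q}$. On the range of $\Pi$ this gives the exact identity
\begin{equation}\label{shift}
e^{aA}U_{a'}=U_{a+a'}\,e^{-aR}.
\end{equation}

Let $a$ be imaginary. Then $e^{aR}$ is unitary, and $e^{aA^*}e^{aA}$ is $e^{\Lambda|a|^2/2}$ times a unitary. Since $U_0$ is isometric, \eqref{Gram} and \eqref{shift} give $\|\Pi V_a\Pi\|\le e^{\Lambda|a|^2/2}$. Matrix elements of $\Pi V_a\Pi$ are trigonometric polynomials in $\pi a/Q$, invariant under $a\mapsto Q-a$. Multiply them by $e^{-\Lambda a(Q-a)/2}$ and apply the maximum principle. We get
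\begin{equation}\label{diag}
\|\Pi V_a\Pi\|\le e^{2\pi\Lambda d(a)},\qquad 0\le\Re a\le Q .
\end{equation}
For real $a$ the left-hand side equals $\|U_a\Pi\|^2$.

Next let $\psi'=\Pi\psi'$, $\psi=\Pi'\psi$ and $x=\Re a\in[0,Q/2]$. By \eqref{shift},
\[
\la\psi'|V_a|\psi\ra=\la U_0e^{\bar aR}\psi',e^{aA^*}U_a\psi\ra,\qquad
\|e^{aA^*}U_a\psi\|=e^{\Lambda|a|^2/2}\|e^{\bar aA}U_a\psi\|=e^{\Lambda|a|^2/2}\|U_{2x}e^{-\bar aR}\psi\| .
\]
With \eqref{Rbd}, and \eqref{diag} applied to $\Pi'$, this yields
\[
\|\Pi V_a\Pi'\|\le C\exp\big\{\tfrac12\Lambda|a|^2+\tfrac12\Lambda'x(Q-2x)\big\}.
\]
This is the claim for $x\le Q/4$. On the line $x=Q/4$ the exponent equals $2\pi\Lambda d(a)-(\Lambda-\Lambda')Q^2/16$. By symmetry, the same bound holds on $x=3Q/4$. The maximum principle extends it to the strip in between.
\end{proof}

\subsection{Proof of Theorem \ref{main} i)}

By Proposition \ref{bounds}, \eqref{sym} and Cauchy's formula, each $V_a$ is a bounded form on some $\mc H^k$, and $\Psi$ is a bounded form on every $\mc H^\epsilon$, $\epsilon>0$. Commuting a smeared field with $H$ differentiates the test function. Hence, as in \cite{FH}, the smeared fields map $\mc D$ to itself, continuously in the Schwartz topology. As $N\le H/m$, the decomposition of a vector over the $\mc H_n$ converges absolutely in $\mc D$. This gives the convergence of the expansions.

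Covariance, the spectral condition and uniqueness of the vacuum are built in. The closure of any smeared local form commutes with the wedge algebras on either side of its support. It is thus affiliated with the corresponding local algebra, and local commutativity follows.

For scattering we repeat the argument of \cite[Section 6]{Le}. Let $f_1,\dots,f_n\in C_c^\infty$ have disjoint supports, in increasing order. Let $G_{k,t}$ be Haag--Ruelle test functions with $\phi_L[G_{k,t}]=z^*(f_k)$ and $\Psi(G_{k,t})\Om=\mc F_1^\Psi z^*(f_k)\Om$. As $t\to+\infty$, $G_{1,t}$ lies to the left of the other functions up to $O(t^{-\infty})$. In $\prod_k\Psi(G_{k,t})\Om$ we may therefore move the first factor next to $\Om$, replace it by $\mc F_1^\Psi\phi_L[G_{1,t}]$, and move it back. By iteration, the outgoing state is $(\mc F_1^\Psi)^nz^*(f_1)\cdots z^*(f_n)\Om$. For $t\to-\infty$ the order is reversed. These vectors are total, and the two orders differ by $\prod S$. \qed

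\medskip
The same argument shows that $\Om$ is cyclic for $\partial_u\Psi$. We record two further facts. Put
\[
\lambda=\frac{\pi m^2}{2gQs},\qquad \mc V=\lambda(V_g+V_{-g})\ge0,\qquad \mc V'=\lambda g(V_g-V_{-g}).
\]
By Lemma \ref{ident}, the two sides of the field equation
\begin{equation}\label{eom}
4\,\partial_u\partial_v\Psi=-\mc V'
\end{equation}
have the same form factors, so it holds on $\mc D$. Secondly,
\begin{equation}\label{cluster}
V_a(u,v)\to1\quad\text{weakly on $\mc D$ as $|u|\to\infty$ with $v$ fixed.}
\end{equation}
Indeed, for $u>0$ the form $V_a(u,0)$ commutes with polynomials $X,Y$ in $\phi_R$. Hence $\la X\Om|V_a(u,0)|Y\Om\ra=\la\Om|V_a(u,0)|X^*Y\Om\ra$, which tends to $\la X\Om,Y\Om\ra$ by the Riemann--Lebesgue lemma. One concludes by density. For $u<0$ one uses $\phi_L$.

\section{The current on a light ray}\label{S4}

From now on $g^2<8\pi$. Then $g<Q/2$, $d(g)=2$ and $Q^2>32\pi$. If $g\ge Q/4$, then $\delta(g)=2-Q^2/32\pi<1$. If $g\le Q/4$, then $\delta(g)\le2/3$. Both $d$ and $\delta$ increase on $[0,Q/2]$.

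We can therefore fix $\delta\in(\frac12,1)$, $r\in(\frac12,1-\frac\delta2)$ and a thin complex neighbourhood $\mc U$ of $[-g,g]$ with the following two properties, both consequences of Proposition \ref{bounds} and a dyadic decomposition. First, for $a\in\mc U$, uniformly for $\psi$ in bounded subsets of $\mc D$,
\begin{equation}\label{onesided}
\|\Pi V_a\psi\|\le C(E_uE_v)^{\delta/2}.
\end{equation}
Secondly, $V_a$ is a continuous form, holomorphic in $a\in\mc U$, on the space
\[
\mc X^r=\textstyle\bigcap_k\mathrm{Dom}\big((1+P_u)^k(1+P_v)^r\big),
\]
and this remains true for slightly smaller $r$.

Let $j=\partial_u\Psi$ and $j(f)=\int f(u)j(u,0)du$ for Schwartz $f$. By \eqref{eom}, $P_vj\psi=jP_v\psi+\frac i4\mc V'\psi$. So \eqref{onesided} shows that $(1+P_u)^{-k}(1+P_v)^rj\psi\in\mc H$ for some $k$, and that $j(f)$ maps $\mc D$ continuously into $\mc X^r$. Commutators below are understood as forms.

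\subsection{The commutation relations}

\begin{prop}\label{vertex}
There is an odd holomorphic function $c$ on $\mc U$, real on $[-g,g]$, such that on $\mc D$
\begin{equation}\label{jV}
[j(f),V_a]=-\tfrac i2\,c(a)f(0)\,V_a .
\end{equation}
\end{prop}

\begin{proof}
Translate $j(f)$ in $v$. The commutator is continuous in $v$, and it vanishes when $uv<0$ on the support of $f$. At $v=0$ it is therefore supported at $u=0$, and equals a finite sum $\sum_kf^{(k)}(0)O_k$. Taking $f$ of small support, we see that the $O_k$ commute with wedge fields translated strictly into their wedge. By continuity, they are local forms. It remains to find their form factors, and by analyticity we may take $a$ real.

Let $\psi\in\mc D_b$ and
\begin{equation}\label{fb}
f(u)=\int_0^\infty b(\ln p)\,e^{-ipu}\frac{dp}p,\qquad 0\le b\in C_c^\infty(\R),\quad\int b=1 .
\end{equation}
Put $f_\theta=f(e^\theta\cdot)$. The operator $j(\bar f_\theta)$ lowers $P_u$ by an amount of order $e^\theta$, so it kills $\psi$ for large $\theta$. Moreover $j(f_\theta)\Om=\ms B_\theta j(f)\Om$, where $\ms B_\theta$ is the boost. Hence
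\[
\sum_ke^{k\theta}\,\overline{f^{(k)}(0)}\,\la\Om|O_k|\psi\ra=-\la U_a\ms B_\theta j(f)\Om,U_a\psi\ra .
\]
The map $U_a$ intertwines $\ms B_\theta$ with the second quantisation of $e^{-i\theta t}$, which tends weakly to the projection on $\ms e(0)$. So the right-hand side tends to $-\la j(f)\Om|V_a|\Om\ra\la\Om|V_a|\psi\ra$. No $f^{(k)}(0)$ vanishes. Thus $O_k=0$ for $k\ge1$, and $O_0$ is a multiple of $V_a$. The properties of $c$ are read off from the vacuum expectation value.
\end{proof}

Set $Z=c'(0)$ and $c=c(g)$. We shall see in Proposition \ref{Weyl} that $Z=1$ and $c=g$. Differentiating \eqref{jV} gives $[j(f_1),j(f_2)]=-\frac i2Z\int f_1'f_2$. In terms of $\ms a(p)=j(e^{ip\,\cdot})$, which lowers $P_u$ by $p$, this means
\begin{equation}\label{current}
[\ms a(p),\ms a(p')^*]=\pi Zp\,\delta_0(p-p'),\qquad \la\Om,j(u,0)j(0,0)\Om\ra=\frac{-Z}{4\pi(u-i0)^2}.
\end{equation}
Keep only the one-particle contribution to this two-point function. As $s\le\pi g/Q$ and $F(i\pi)\le1$, we get
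\begin{equation}\label{Zlow}
Z\ge2(\mc F_1^\Psi)^2\ge\frac{8\pi}{gQ}>\frac12 .
\end{equation}

The following argument is in the spirit of \cite{Bu}.

\begin{lemma}\label{Pj}
The $j(f)$ extend to $\mc X^0$ and leave it invariant, and $P^j:=\frac1{\pi Z}\int_0^\infty\ms a(p)^*\ms a(p)\,dp\le P_u$.
\end{lemma}

\begin{proof}
Suppose that $j(f)$ lowers $P_u$ by at least $p$, and let $\gamma=[j(f),j(\bar f)]$. Let $n(E)$ be the squared norm of $j(f)$ on $\{P_u\le E\}$. The commutation relation bounds the squared norm of $j(\bar f)$ there by $n(E)+\gamma$. By duality $n(E+p)\le n(E)+\gamma$, so $n(E)\le\gamma E/p$. A dyadic decomposition in frequency gives the first claim.

Now let $b_1,\dots,b_k$ be such operators, normalised as independent oscillators, with $b_i$ lowering $P_u$ by at least $p_i$. On $\{P_u\le E\}$ one has $\prod b_i^{n_i}=0$ whenever $\sum n_ip_i>E$. Thus $\sum p_ib_i^*b_i\le E$ there. Refining the choice of modes gives $P^j\le E$ on this subspace. Since $P^j$ commutes with $P_u$, the claim follows.
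\end{proof}

\begin{prop}\label{Fisher}
One has $|c'(a)|\le\sqrt Z$ on $[-g,g]$. In particular $Z\le1$ and $|c|\le g\sqrt Z$.
\end{prop}

\begin{proof}
Let $f$ be as in \eqref{fb}, with $\int b$ arbitrary for the moment. We claim that for $a\in\mc U$,
\begin{equation}\label{jVj}
\la j(f)\Om|V_a|j(f)\Om\ra=\|j(f)\Om\|^2+\tfrac14c(a)^2f(0)^2 .
\end{equation}
On vectors of bounded $P_u$, the operator $j(\bar f)$ is bounded on $\mc X^0$, and from some $\mc X^k$ to $\mc X^r$. By interpolation it is bounded from $\mc X^r$ to $\mc X^\epsilon$ for some $\epsilon>0$. For small $|a|$, Proposition \ref{bounds} shows that $\la\Om|V_a|\,\cdot\,\ra$ is continuous on $\mc X^\epsilon$. So \eqref{jV} may be applied between $\Om$ and $j(f)\Om$, which gives \eqref{jVj} for small $a$. Both sides are holomorphic on $\mc U$, whence the claim.

Now let $a$ be real and $\int b=1$. Put $\xi=(j(f)-\frac i2c(a))\Om$ and $\xi_l=\int_0^l\ms B_\theta\xi\,d\theta$. Applying \eqref{jV} and \eqref{jVj} to the profile $b*\mathbf 1_{[0,l]}$, we find
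\[
\|U_a\xi_l\|^2=\pi Z\int(b*\mathbf 1_{[0,l]})^2\le\pi Zl,\qquad \la\Om|\partial_aV_a|\xi_l\ra=\tfrac i2c'(a)\,l .
\]
Fix $\epsilon>0$ and truncate $\xi$ to $P_v\le e^{\epsilon l}$. By boost covariance, this changes both quantities by exponentially small amounts. Use \eqref{shift} with $[l_1,l_2]=[-2\epsilon l,l+2\epsilon l]$. Its derivative gives
\[
\la\Om|\partial_aV_a|\xi_l\ra=\la\ms e(0),AU_a\xi_l\ra+\la\Om|V_a|R\xi_l\ra .
\]
The last term is exponentially small, by \eqref{Rbd} and boost covariance. The first is at most $\sqrt\Lambda\,\|U_a\xi_l\|$ in modulus. By \eqref{Lam}, letting $l\to\infty$ gives $|c'(a)|^2\le(1+4\epsilon)Z$.
\end{proof}

\subsection{The stress tensor}

Let $T=Z^{-1}\!:\!j(0)^2\!:$, normally ordered with respect to the $\ms a(p)$, $p>0$. By Lemma \ref{Pj} it is a continuous form on $\mc D$. It is local, being a limit of point-split products.

We call \emph{plateau} a function $\chi=\eta^2$, $\eta=\cos\vartheta$, where $\vartheta:\R\to[0,\frac\pi2]$ is smooth, vanishes on an interval, and equals $\frac\pi2$ outside a larger one. Let $k$ be a plateau equal to $1$ near $0$, and $k_n=k(\cdot/n)$. Then
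\begin{equation}\label{TPj}
T(k_n):=\int k_n(u)T(u,0)\,du\longrightarrow P^j\qquad\text{weakly on }\mc D .
\end{equation}
Indeed, the terms $\ms a\ms a$ and $\ms a^*\ms a^*$ have the kernel $\wh k_n(p+p')$, which tends weakly to zero in $L^2(\R_+^2)$.

\begin{prop}\label{Sugawara}
One has $P^j=P_u$ and $\partial_vT=-\ms q\,\partial_u\mc V$, where $\ms q=gQ/16\pi$.
\end{prop}

\begin{proof}
The form factors of $T$ vanish for $n=0$ and for odd $n$. They are homogeneous of degree $2$ in the $x_j$. They are square integrable after division by a power of $1+\sigma_+$, since the two-point function of $T$ on the light ray is a multiple of $(u-i0)^{-4}$. Let $T'$ be the part of $O_{\sigma_+p'}$ which commutes with $(-1)^N$. By Lemma \ref{ident} its form factors are $\frac is\frac{\sigma_+}{\sigma_-}\mc F_n^g$ for even $n\ge2$. They have the same three properties, as $\mc F_n^g$ is bounded on $\R^n$.

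Let $O$ be a linear combination of $T$ and $T'$, and suppose that $\mc F_n$ is its first non-zero form factor. Write the commutation with $\phi_L(f(\cdot-i\pi))$ and with $\phi_R(f(\cdot+i\pi))$ between $\Om$ and $\mc H_{n-1}$. The same one-particle matrix element appears in both relations. So, for almost every $\be'\in\R^{n-1}$,
\[
\int f(\be-i\pi)\,\mc F_n(\be,\be')\,d\be=\int f(\be+i\pi)\,\mc F_n(\be',\be)\,d\be .
\]
By the Paley--Wiener theorem, $\mc F_n(\cdot,\be')$ extends to the strip $0<\Im\be<2\pi$, in an exponentially weighted Hardy class, with upper boundary value $\mc F_n(\be',\cdot)$. The product $\prod_{j<k}F(\be_{jk})$ has the same monodromy. Hence
\[
\mc P=\mc F_n\prod_{j<k}\frac{x_j-x_k}{F(\be_{jk})}
\]
is a Laurent polynomial of bounded degree in $x_1$. Being antisymmetric, it is a Laurent polynomial in all variables, divisible by $\prod_{j<k}(x_j-x_k)$. Square integrability as $x_1\to0$ forces it to be a polynomial divisible by $x_1\cdots x_n$. Comparing degrees, $n=2$ and $\mc F_2$ is a multiple of $x_1x_2F(\be_{12})$.

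It follows that the form factors of $T$ are proportional to those of $T'$. Therefore $\partial_vT=-\ms q\,\partial_u\mc V$ for some constant $\ms q$. By \eqref{TPj} and \eqref{cluster}, $P^j$ then commutes with $P_v$. By \eqref{current}, $P_u-P^j$ commutes with the $j(f)$, and hence with the field $\partial_u\Psi$. It kills the cyclic vector $\Om$, so it vanishes.

On $\mc H_1$, the equality $P^j=P_u$ says that the kernel of $T$ has diagonal value $(me^\be/2)^2$. The regular part of the kernel of $\mc V$ has diagonal value $2\lambda\mc F_2^g(\be+i\pi,\be)=8\lambda s$. The conservation law thus gives $8\lambda s\,\ms q=m^2/4$, which is the stated value.
\end{proof}

\section{The canonical structure at fixed time}\label{S5}

\subsection{Short distance expansions}

For $\psi,\psi'\in\mc D_b$, write $\la\,\cdot\,\ra=\la\psi'|\cdot|\psi\ra$. A product $\la O(u,v)O'\ra$ is holomorphic for $\Im u,\Im v<0$. We consider it at the points
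\begin{equation}\label{points}
u=r_1e^{-i\alpha},\qquad v=-r_2e^{i\alpha},\qquad0<\alpha<\pi,\qquad r_1,r_2>0\text{ bounded}.
\end{equation}
The Euclidean points $(t,x)=(-i\tau,x)$ are those with $r_1=r_2$. The estimates below are uniform for unit vectors $\psi,\psi'$ whose energy is below a given bound.

\begin{lemma}\label{OPE}
At the points \eqref{points}, for $a,a'\in\mc U$,
\begin{gather}
|\la V_a(u,v)V_{a'}\ra|\le C|uv|^{-\delta},\label{VV}\\
\la j(u,v)V_a\ra=-\frac{c(a)}{4\pi u}\la V_a\ra+O\big(1+|u|^{-\delta}|v|^{1-\delta}\big).\label{jVope}
\end{gather}
The same expansion holds for $\la V_a\,j(u,v)\ra$ at the opposite points. For $r_1=r_2$,
\begin{equation}\label{jj}
\la j(u,v)j\ra=-\frac{Z\la1\ra}{4\pi u^2}+Z\la T\ra-\frac{gc}{16\pi}\frac vu\la\mc V\ra+O(r_1^{2-2\delta}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{onesided}, the product in \eqref{VV} is $O(|\Im u\,\Im v|^{-\delta})$. This suffices for $\alpha$ away from $0$ and $\pi$. For $\alpha$ near $0$, restrict the product to the complex line $(u,v)=(r_1'(z+1),r_2'(z-1))$. By locality it continues across $-1<z<1$ to the oppositely ordered product. So it is holomorphic in the unit disc and is $O((r_1'r_2')^{-\delta}|\Im z|^{-2})$. The maximum principle, applied after multiplication by $(1-4z^2)^2$, bounds it by $C(r_1'r_2')^{-\delta}$ near $z=0$. Take $z=-i\tan\alpha$ and $r_k'=r_k\cos\alpha$. The case of $\alpha$ near $\pi$ is identical.

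At $v=0$, the two orderings of $j(u,0)$ and $V_a$ are holomorphic in opposite half planes, and their jump is \eqref{jV}. Both thus equal $-c(a)\la V_a\ra/4\pi u$ plus a common entire function. Integrate $\partial_vj=-\mc V'/4$ along the segment from $0$ to $v$, and use \eqref{VV}. This gives \eqref{jVope}.

By \eqref{jVope} and translation invariance,
\[
\partial_v\la j(u,v)j\ra=-\tfrac14\la\mc V'(u,v)j\ra=-\frac{gc}{16\pi u}\la\mc V(u,v)\ra+O\big(1+|u|^{-\delta}|v|^{1-\delta}\big).
\]
Integrating from $v=0$, where the definition of $T$ applies, gives \eqref{jj}.
\end{proof}

From now on, fields smeared with a function of $x$ are taken at $t=0$. To avoid confusion with the light ray, we write $J=\frac12(\varpi-\partial_x\vp)$ for the time zero value of $j$, and $\bar J=\frac12(\varpi+\partial_x\vp)$ for its mirror image. Fix $0<\epsilon_0<1-\delta$.

\begin{lemma}\label{CCR}
Let $f,h\in C_c^\infty(\R)$ and $\psi\in\mc D_b$. Then $V_a(h)\psi\in\mc H^{-1/2+\epsilon_0}$, $J(f)\psi\in\mc H^{1/2+\epsilon_0}$, and
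\begin{equation}\label{decay}
\|(1+H)^{1/2}J(fe^{-ipx})\psi\|=O(p^{-\epsilon_0})\qquad\text{as }p\to+\infty .
\end{equation}
On $\mc D_b$ one has $[\vp(f),\vp(h)]=[\varpi(f),\varpi(h)]=[\vp(f),V_a(h)]=0$ and
\begin{equation}\label{ccr}
[\varpi(f),\vp(h)]=-iZ\int fh,\qquad[\varpi(f),V_a(h)]=-ic(a)V_a(fh).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{VV}, $\|e^{-\tau H}V_a(h)\psi\|^2\le C\|h\|_\infty^2\tau^{1-2\delta}$ for $h$ supported in a fixed interval. This is the first claim. The field equation gives
\begin{equation}\label{HJ}
HJ(f)\psi=J(f)H\psi-iJ(f')\psi+\tfrac i2\mc V'(f)\psi .
\end{equation}
Iterating this, starting from an a priori bound in some $\mc H^{-k}$, gives the second claim.

Let $\tau\to0$ in \eqref{jj}. We obtain, as distributions,
\begin{equation}\label{kernel}
\la J(x)J(y)\ra=\frac{-Z\la1\ra}{4\pi(x-y+i0)^2}+\mc N(x,y),\qquad\mc N(x,x)=Z\la T(x)\ra+\frac{gc}{16\pi}\la\mc V(x)\ra .
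\end{equation}
The function $\mc N$ is locally bounded and continuous at the diagonal. It is symmetric, by locality. In particular $J(fe^{-ipx})\psi$ is bounded in $\mc H$ for $p\ge0$. By \eqref{HJ}, $(H+p)J(fe^{-ipx})\psi$ is then bounded in $\mc H^{-1/2+\epsilon_0}$, which implies \eqref{decay}.

At Euclidean points the remainders in \eqref{jVope} are dominated by the integrable function $C|x|^{1-2\delta}$. For $x\ne0$ they have the same limit for both orderings as $\tau\to0$. Hence $[J(f),V_a(h)]=-\frac i2c(a)V_a(fh)$. By reflection, the same holds for $\bar J$. This gives the commutators of $V_a$ with $\varpi$ and $\partial_x\vp$. For $\vp(f)$, subtract from $f$ a distant function with the same integral. Differentiating at $a=0$ gives the commutators with $\vp$. Finally, $[J,J]$ is read off from \eqref{kernel}, and it yields $[\varpi,\varpi]=0$.
\end{proof}

\subsection{The local energy}

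For a plateau $\chi=\eta^2$ define
\[
P_u(\chi)=\int\chi(x)\,(T+\ms q\mc V)(x)\,dx,\qquad\mc S(\eta)[\psi]=\frac1{\pi Z}\int_0^\infty\|J(\eta e^{-ipx})\psi\|^2dp .
\]
Let $P_v(\chi)$ and $\bar{\mc S}(\eta)$ be the analogous forms built from the mirror fields. Writing an energy density as a sum of squares is the usual device behind quantum energy inequalities \cite{FE}.

\begin{prop}\label{energy}
Let $\varsigma=\frac g{8\pi}(Q-c/Z)$. Then $\varsigma>0$, and on $\mc D_b$
\begin{equation}\label{squares}
P_u(\chi)=\mc S(\eta)+\frac\varsigma2\mc V(\chi)-\frac{\|\eta'\|_2^2}{8\pi}\le C(1+H).
\end{equation}
Moreover $P_u(\chi)$ maps $\mc D$ into $\mc H$. If $\chi=1$ near $\bar I$, then $[P_u-P_u(\chi),A]=0$ on $\mc D$ for all $A\in\mc A(I)$.
\end{prop}

\begin{proof}
By \eqref{Zlow} and Proposition \ref{Fisher}, $c/Z\le\sqrt2\,g<Q$, so $\varsigma>0$. Insert \eqref{kernel} and a factor $e^{-\epsilon p}$ into $\mc S(\eta)$. The singular term contributes $\|\eta'\|^2_2/8\pi$ in the limit $\epsilon\to0$. By its symmetry, $\mc N$ is integrated against the Poisson kernel, and contributes $Z^{-1}\int\chi\,\mc N(x,x)$. This proves the equality in \eqref{squares}.

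The same computation on the light ray gives $T(\eta^2)\ge-\|\eta'\|_2^2/8\pi$. Apply it to a plateau $k$, and to $k_n(1-k)$ with $n\to\infty$. We get $-C\le T(k)\le P_u+C$, where $C$ depends only on the shape of the two edges of $k$. By the conservation law, for $0\le h\in C_c^\infty$,
\[
\iint k'(u)h(v)\,\mc V(u,v)\,du\,dv\le C'(1+H).
\]
Send the descending edge of $k$ to infinity and use \eqref{cluster}. As $\mc V\ge0$, it follows that the integral of $\mc V$ over any bounded space-time region is at most $C(1+H)$. Now take $k(u)=\chi(-u)$. The conservation law gives
\begin{equation}\label{Stokes}
P_u(\chi)=\int k(u)T(u,0)\,du+\ms q\int du\,k'(u)\int_0^{-u}\mc V(u,v)\,dv ,
\end{equation}
whence the inequality in \eqref{squares}.

Next, $i[H,P_u(\chi)]=P_u(\chi')-2\ms q\mc V(\chi')$, and $\mc V(\chi')\mc D\subset\mc H^{-1}$ by \eqref{onesided}. By iteration, $P_u(\chi)\mc D\subset\mc H$.

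By weak continuity, it is enough to prove the last claim when $t\mapsto\alpha_t(A)$ is norm smooth, so that $A$ and $A^*$ preserve $\mc D$. By locality, $[P_u(\chi),A]$ does not depend on $\chi$. Use \eqref{Stokes} with $k=k_n$. The first term tends to $P_u$. In the second, only a bounded range of $v$ contributes to the commutator with $A$. This contribution tends to zero by \eqref{cluster}.
\end{proof}

\subsection{The Weyl relations}

For real $w=(f,h)\in C_c^\infty(\R)^2$, let $\Phi(w)=\vp(f)+\varpi(h)$.

\begin{prop}\label{Weyl}
One has $Z=1$, $c=g$ and $\varsigma=1$. The operators $\Phi(w)$ are bounded from $\mc H^{1/2}$ to $\mc H$ and essentially self-adjoint. The unitaries $W(w)=e^{i\Phi(w)}$ satisfy the Weyl relations and preserve $\mc H^{1/2}$. They belong to $\mc A(I)$ if $w$ is supported in $I$. For bounded, compactly supported $k$, one has on $\mc H^{1/2}$
\begin{equation}\label{cov}
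W(w)^*V_{\pm g}(k)W(w)=V_{\pm g}(ke^{\mp gh}).
\end{equation}
\end{prop}

\begin{proof}
Let $h$ be supported in $\{\eta=1\}$, and write it as a superposition of the functions $\eta e^{-ipx}$. The part $p>0$ of $J(h)$ is controlled by $\mc S(\eta)$. So is the part $p<0$, by the commutation relations. Thus
\begin{equation}\label{linear}
\|\varpi(h)\psi\|^2+\|\vp(h')\psi\|^2\le C_h\big(\mc S(\eta)+\bar{\mc S}(\eta)+1\big)[\psi],
\end{equation}
and the right-hand side is controlled by $1+H$. The form $\vp(f)$ maps $\mc H^\epsilon$ to $\mc H^{-\epsilon}$. As $i[H,\vp(f)]=\varpi(f)$, it also maps $\mc H^{1+\epsilon}$ to $\mc H^{1-\epsilon}$. By interpolation it maps $\mc H^{1/2}$ to $\mc H$.

The commutator $i[H,\Phi(w)]=\varpi(f)+\vp(h'')-\mc V'(h)$ is a bounded form on $\mc H^{1/2}$, by \eqref{squares} and $V_{\pm g}\ge0$. By the commutator theorem \cite{Fr}, $\Phi(w)$ is essentially self-adjoint on $\mc D_b$, and $e^{it\Phi(w)}$ is a strongly continuous group on $\mc H^{1/2}$. Since $\Phi(w)$ commutes on $\mc D$ with the wedge unitaries, $W(w)\in\mc A(I)$.

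The commutator bound also shows that $\Phi(w)$ maps $\mc H^{3/2}$ to $\mc H^{1/2}$. Regularising with $(1+\epsilon H)^{-1}$, we see that $\mc D_b$ is a core for the generator of the group on $\mc H^{1/2}$. The relations of Lemma \ref{CCR} can therefore be integrated along this group. This gives the Weyl relations with constant $Z$, and \eqref{cov} with $c$ in place of $g$ in the exponent.

It remains to compute the constants. Apply the last claim of Proposition \ref{energy} to $A=e^{it\bar J(f)}$, which leaves $\mc S(\eta)$ invariant. Differentiating at $t=0$,
\[
-\tfrac14\mc V'(f)=i[P_u,\bar J(f)]=\tfrac{\varsigma}2\,i[\mc V(\chi),\bar J(f)]=-\frac{\varsigma c}{4g}\mc V'(f).
\]
So $\varsigma c=g$. In terms of $g'=c/\sqrt Z>0$, this reads
\[
\sqrt Z\,\Big(g+\frac{8\pi}g\Big)=g'+\frac{8\pi}{g'} .
\]
By Proposition \ref{Fisher}, $Z\le1$ and $g'\le g$. The function $x+8\pi/x$ is strictly decreasing on $(0,\sqrt{8\pi})$. Hence $Z=1$ and $g'=g$.
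\end{proof}

\section{Identification of the local dynamics}\label{S6}

\subsection{The locally Fock property}

Let $(\vp_0,\varpi_0)$ be the canonical fields on $\mf F_L$. Let $I_0\Subset I_1$ be intervals, viewed both in $\R$ and in $\T_L$. Choose a smooth angle $\vartheta$ equal to $0$ near $\bar I_0$ and to $\pi/2$ outside a compact subset of $I_1$. Put $\ms c=\cos\vartheta$ and $\ms s=\sin\vartheta$. Let $b$ have small compact support, with $b'=\delta_0-\varrho$ and $\varrho$ smooth. Set $Dh=b*(\vartheta'h)$, which is supported in $I_1\setminus\bar I_0$. On $\mc H\otimes\mf F_L$ define
\begin{equation}\label{split}
\begin{aligned}
\wh\vp&=-\ms s\vp+\ms c\vp_0,&\qquad\wt\varpi&=\ms c\varpi+\ms s\varpi_0,\\
\wt\vp&=\ms c\vp+\ms s\vp_0-D\wh\vp,&\wh\varpi&=-\ms s\varpi+\ms c\varpi_0+D^{t}\wt\varpi .
\end{aligned}
\end{equation}
This is a rotation followed by a shear, hence an invertible canonical transformation. It yields two commuting Weyl systems, $\wt W$ on $\T_L$ and $\wh W$ on $\R$. On $I_0$, the system $\wt W$ coincides with $W\otimes1$. The shear is needed to keep the energy finite: it ensures that
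\begin{equation}\label{Jtilde}
\wt J=\ms cJ+\ms sJ_0-\tfrac12\varrho*(\vartheta'\wh\vp),
\end{equation}
where the last term is smooth.

Let $\wt{\mc E}$ be the form $\mc E$ built from the tilde fields. Apart from the zero mode, it is the sum of $\frac2L\|\wt J(e^{-ipx})\,\cdot\,\|^2$ over $p\in\frac{2\pi}L\mathbb N^*$, plus the mirror sum. Let $\eta=1$ on $I_1$, and let $f_0\in C_c^\infty(I_1)$ have integral $1$. Expand $\ms ce^{-ipx}$ in the functions $\eta e^{-ip'x}$. The coefficients decay rapidly in $p-p'$. Schur's test and \eqref{linear} then give
\begin{equation}\label{Etilde}
\wt{\mc E}\le C\big(\mc S(\eta)+\bar{\mc S}(\eta)+\vp(f_0)^2\big)\otimes1+C\,1\otimes\mc E
\end{equation}
on the algebraic tensor product $\mc C=\mc H^{1/2}\odot\DD$.

A regular Weyl system whose number form is densely defined is a multiple of the Fock representation \cite[Theorem 5.2.14]{BR}. Thus
\[
\mc H\otimes\mf F_L\simeq\mf F_L\otimes\mf K,
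\]
with $\wt W$ acting on the first factor. By Lemma \ref{dense} with $\mf v=0$, $\mc C$ is dense in $\DD\otimes\mf K$. The construction and \eqref{Etilde} only use the commutation relations. They apply equally, with the same constants, when $\mc H$ is replaced by the Fock space of another circle.

Let $\mc W(I)$ be the von Neumann algebra generated by the $W(w)$ with $w$ supported in $I$.

\begin{prop}\label{slice}
If $I\Subset I_1$, then $\mc A(I)\subset\mc W(I_1)$. The system $W$ is irreducible. For $|I|<L$ there is a faithful normal representation $\iota_L$ of $\mc A(I)$ on $\mf F_L$, inherited from a slightly larger algebra $\mc W(I_0)$, which sends each $W(w)$ to the corresponding Fock operator.
\end{prop}

\begin{proof}
We first show that an element $X\in\mc A(I_1)$ commuting with all $W(w)$ is a scalar. Take $\chi=1$ near $\bar I_1$, and a splitting \eqref{split} whose inner interval contains the support of $\chi$. By \eqref{squares}, $P(\chi):=P_u(\chi)-P_v(\chi)$ equals $\mc S(\eta)-\bar{\mc S}(\eta)$. The latter is a bounded form on $\DD\otimes\mf K$ which acts on the first factor. By density of $\mc C$, for $\psi\in\mc D$ and all $\Xi\in\DD\otimes\mf K$,
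\[
\la P(\chi)\psi\otimes1,\Xi\ra=\la\psi\otimes1|\mc S(\eta)-\bar{\mc S}(\eta)|\Xi\ra .
\]
The operator $X\otimes1$ acts on the factor $\mf K$. Hence $[P(\chi),X]=0$ on $\mc D$, and $X$ commutes with $P$ by Proposition \ref{energy}. So $X\Om\in\mathbb C\Om$. Since $\Om$ is separating, $X$ is a scalar.

Now let $A\in\mc A(I)$, and use a splitting with $I\Subset I_0\Subset I_1$. Then $A\otimes1$ commutes with $\wh W$. Let $E_{ik}$ be matrix units of the type I factor $\wt W''\subset\mc W(I_1)\bar\otimes B(\mf F_L)$. The operators $\sum_kE_{ki}(A\otimes1)E_{lk}$ lie in $\mc A(I_1)\bar\otimes B(\mf F_L)$. They commute with $\wt W$ and $\wh W$, hence with both original Weyl systems. By the first step they are scalars. Thus $A\otimes1\in\wt W''$, which gives the inclusion and defines $\iota_L$.

Finally, the algebras $\mc A(I)$ have the unique vacuum $\Om$ as a cyclic vector, so together they are irreducible.
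\end{proof}

This proves Theorem \ref{main} ii).

\subsection{The potential}

Fix a plateau $\chi=\eta^2$ supported in $I\Subset I_0$. The local energy is
\begin{equation}\label{K}
K=P_u(\chi)+P_v(\chi)=\mc S(\eta)+\bar{\mc S}(\eta)+\mc V(\chi)-\|\eta'\|_2^2/4\pi .
\end{equation}
It is a semibounded operator on $\mc D$, hence a closable form. For $|f|\le C\chi$, the forms $V_{\pm g}(f)$ are bounded on the domain of its closure. All these forms are invariant under the wedge unitaries on both sides of $I$. They are therefore affiliated with $\mc A(I)$, and $\iota_L$ transports them to forms $K^L$ and $\mf v_\pm(f)$ on $\mf F_L$.

Let $\mc Q$ be the intersection of $\DD$ with the form domain of $K^L$. The identity \eqref{K} persists on $\mc Q$, because the operators $J(\eta e^{-ipx})$ are closable. On $\mf F_L$ one has $\mc S+\bar{\mc S}\le C\mc E$. Hence $\mc Q$ is complete for the norm defined by $\mc E+\mf v_+(\chi)+\mf v_-(\chi)$. It contains the components in $\mf F_L$ of all vectors of $\mc C$. By \eqref{cov}, it satisfies the hypotheses of Lemma \ref{dense} i).

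\begin{prop}\label{potential}
There is a constant $\ms w\in(0,\infty)$, independent of $L$ and $\chi$, such that
\[
\mf v_\pm(f)[\psi]=\ms w\int f|\psi|^2d\mf m_\pm\qquad\text{for all }\psi\in\mc Q .
\]
\end{prop}

\begin{proof}
By the symmetry $\vp\mapsto-\vp$ it suffices to treat $\mf v_+$. This positive form is invariant under all $e^{i\vp(h)}$. By Bochner's theorem there are finite measures $\mf n_{\psi',\psi}$ on $\R^{\mathbb N}\times I$ such that
\[
\int G(q)f(x)\,d\mf n_{\psi',\psi}=\la\psi'|\mf v_+(\chi f)|G\psi\ra,\qquad G\in\mathrm{Cyl}.
\]
The measures $\mf n_\psi=\mf n_{\psi,\psi}$ are positive, and the Cauchy--Schwarz inequality holds.

\smallskip\noindent\emph{Step 1: $\mf n_\psi\ll\mf m_+$.}
This property is stable under sums and under limits in the form norm of $K^L$. So it suffices to prove it for the $\mf K$-valued functions $\Xi=\psi\otimes\xi$, where $\psi\in\mc D_b$ and $\xi$ is a polynomial in finitely many modes. The infinitesimal version of \eqref{cov}, with $\varpi(e_k)=-i(\partial_k-\omega_kq_k)$, reads
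\[
\int f\,\big[\partial_kG-(2\omega_kq_k-ge_k(x))G\big]\,d\mf n_\Xi=-2\int fG\,d\,\Re\,\mf n_{\Xi,\partial_k\Xi}.
\]
The left-hand side would vanish for $\mf m_+$. Thus, given $x$, the logarithmic derivative of $\mf n_\Xi$ relative to $\mf m_+$ in the direction $q_k$ has squared $L^2(\mf n_\Xi)$ norm at most
\[
4\,\mf v_+(\chi)[\partial_k\Xi]=8\omega_k\,\mf v_+(\chi)[\wt a_k\Xi].
\]
Apply the Gaussian logarithmic Sobolev inequality to any finite set of modes, conditionally on $x$. The averaged relative entropy is at most
\[
2\sum_k\mf v_+(\chi)[\wt a_k\Xi]\le C\sum_k\|(1+H)^{1/2}\,\wt a_k\Xi\|^2\le C'\sum_k(1+k)^{-1-2\epsilon_0}<\infty .
\]
Here we used \eqref{squares}, \eqref{Jtilde} and \eqref{decay}. So the conditional laws are absolutely continuous. The $x$-marginal of $\mf n_\Xi$ has a bounded density, and the claim follows.

\smallskip\noindent\emph{Step 2: the density.}
Let $\psi\in\mc Q$ and $G\in\DD$ be bounded. Approximate $G$ boundedly by elements of $\mathrm{Cyl}$, in $\DD$ and quasi-everywhere. By Step 1 and Lemma \ref{FK}, $G\psi\in\mc Q$ and $\mf n_{\psi',G\psi}=G\,\mf n_{\psi',\psi}$. Applying this to the product of two bounded elements of $\mc Q$ gives
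\[
|\psi_1|^2\,\mf n_{\psi_2}=|\psi_2|^2\,\mf n_{\psi_1}.
\]
Also, $\mf n_\psi$ does not charge $\{\psi=0\}$. Indeed, with $G_n=|\psi|^2/(|\psi|^2+1/n)$, the sequence $G_n\psi$ is bounded in $\mc Q$ and converges weakly to $\psi$. So $\int G_n\,d\mf n_\psi$ tends to the total mass of $\mf n_\psi$.

Bounded elements are dense in $\mc Q$ by Lemma \ref{dense}. Hence there is a measurable function $\ms w(\vp,x)\in[0,\infty]$ with $\mf n_\psi=\chi\,\ms w\,|\psi|^2\,\mf m_+$ for all $\psi\in\mc Q$. Here we set $\ms w=\infty$ where all $\psi$ vanish, and $\infty\cdot0=0$.

Under a shift of finitely many modes, $\mf n_\psi$ and $|\psi|^2\mf m_+$ transform in the same way, by \eqref{cov} and the Cameron--Martin formula. So $\ms w$ is invariant under such shifts. By Kolmogorov's zero-one law, $\ms w$ depends on $x$ only.

\smallskip\noindent\emph{Step 3: independence of $x$ and $\chi$.}
Since $\la\Om|V_g(x)|\Om\ra=1$, the function $1/\ms w(x)$ is the density of the $x$-marginal of $|\Om\otimes1|^2\mf m_+$. Hence $0<\ms w(x)<\infty$ almost everywhere, and $\ms w$ does not depend on $\chi$. The representation $\iota_L$ intertwines translations with rotations of the circle, since it does so on Weyl operators. Rotations preserve $\mc E$ and $\mf m_+$. So $\ms w$ is a constant $\ms w_L$.

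\smallskip\noindent\emph{Step 4: independence of $L$.}
Consider a second circle, of length $L'$. By Lemma \ref{dense} ii), its space $\mc Q$ contains the constant function $1$. Apply \eqref{split} with $\mf F_{L'}$ in place of $\mc H$. The vector $1\otimes1$ becomes an element $\Xi$ of $\DD\otimes\mf K'$ over the circle of length $L$. It induces on $\mc A(I)$ the same state as $1\in\mf F_{L'}$. By \eqref{Fatou},
\[
\ms w_{L'}\,c_{L'}\int\chi=\ms w_L\int\chi|\Xi|^2d\mf m_+\le\ms w_L\,c_{L'}\int\chi .
\]
Exchanging $L$ and $L'$ gives $\ms w_L=\ms w_{L'}$.
\end{proof}

\subsection{The time evolution}

From now on we set $\mu=\lambda\ms w$.

\begin{prop}\label{dynamics}
Let $I'$ be a bounded interval and $t_0>0$. If $L$ is large enough, then
\[
\iota_L(\alpha_t(A))=e^{itH_L}\iota_L(A)e^{-itH_L}\qquad\text{for }A\in\mc A(I'),\ |t|\le t_0 .
\]
\end{prop}

\begin{proof}
After enlarging $I'$ slightly, we may assume that $A$ is unitary and that $t\mapsto\alpha_t(A)$ is norm smooth. Choose $\chi=\eta^2$ equal to $1$ near an interval in which all $\alpha_t(A)$, $|t|\le t_0$, are localised.

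On $\mf F_L$, the computation leading to \eqref{squares} shows that
\begin{equation}\label{freesq}
\mc S(\eta)+\bar{\mc S}(\eta)-\frac{\|\eta'\|_2^2}{4\pi}=\int\eta^2\Big(:\!J_0^2\!:+:\!\bar J_0^2\!:-\frac\pi{6L^2}\Big)
\end{equation}
for any smooth real $\eta$ supported in an arc. Apply this also to $\eta_1=\sqrt{1-\chi}$. By Lemma \ref{FK} and Proposition \ref{potential}, we have on $\mc C$
\[
H_L^\chi\otimes1_{\mf K}=K\otimes1+\big(\mc S(\eta_1)+\bar{\mc S}(\eta_1)\big)\otimes1_{\mf K}+\text{const}.
\]
By Lemma \ref{dense} ii), $\mc C$ is a form core for the left-hand side.

The operator $A\otimes1$ preserves $\mc C$. It commutes with the linear fields that make up the second term. By Proposition \ref{energy}, $[K,A]=[H,A]$, and this is bounded. Hence conjugation by the unitary $\iota_L(A)$ changes the form of $H_L^\chi$ by a bounded operator. So $\iota_L(A)$ preserves the domain of $H_L^\chi$, and $[H_L^\chi,\iota_L(A)]=\iota_L([H,A])$. The same holds for $\alpha_t(A)$. Integrating in $t$ gives the claim with $H_L^\chi$ in place of $H_L$.

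The argument is unchanged if we add to $H_L^\chi$ the bounded operator
\[
\min\Big\{n,\ 2\mu\,\epsilon^{g^2/4\pi}\int(1-\chi)\cosh(g\vp_\epsilon)\,dx\Big\},
\]
which commutes with the $\iota_L(\alpha_t(A))$ for small $\epsilon$. Let $n\to\infty$ and then $\epsilon\to0$. By the Feynman--Kac formula, these Hamiltonians converge to $H_L$ in the strong resolvent sense.
\end{proof}

\section{The infinite volume limit}\label{S7}

\subsection{Uniqueness of the vacuum}

We first show that a state of bounded energy looks like the vacuum at most places.

\begin{lemma}\label{average}
Let $A\in\mc A(I)$ with $\la\Om,A\Om\ra=0$, and let $\Pi$ project on a bounded range of energies. Then $\big\|\Pi\,\frac1n\int_0^n\ms T_x(A)\,dx\,\Pi\big\|\to0$.
\end{lemma}

\begin{proof}
Use the momenta $p=m\sinh\be$ as variables. Consider bounded sequences $\psi_n\in\mc G_n\otimes\mc H_k$, where the $\mc G_n$ are auxiliary Hilbert spaces and the momenta stay in a fixed compact set. Call such a sequence \emph{escaping} if every compact operator acting on one of the $k$ variables sends it to a sequence tending to zero. For bounded $\xi_n\in\Pi\mc H_k$, the functions $x\mapsto n^{-1/2}e^{ixP}\xi_n$ on $[0,n]$ are escaping, by Plancherel's formula. So it suffices to show that $\la\psi_n',A\psi_n\ra\to0$ for escaping sequences with $k'$ and $k$ particles.

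We use induction on $k+k'$. The case $k=k'=0$ is the hypothesis, and we may assume $k'\ge1$. View $z$ and $z'$ as maps from $\mc H$ to $\mc H_1\otimes\mc H$. Let $h\in C_c^\infty$ equal $1$ on the relevant momenta, and let $X=i\partial_p$. Take a smooth partition $1=w_-+w_0+w_+$ by functions of $X/\ell$, supported in $X<-\ell$, $|X|<2\ell$ and $X>\ell$. Then
\[
k'\la\psi_n',A\psi_n\ra=\la z\psi_n',(w_-+w_0+w_+)\,h\,zA\psi_n\ra .
\]
The term with $w_0$ tends to zero, because $hw_0$ is compact.

The position representation of $hz$ is $x\mapsto\phi_L[G_x]$, where $G_x$ is the translate of a fixed Schwartz function. At fixed particle numbers, $[\phi_L[G_x],A]=O(|x|^{-\infty})$ as $x\to-\infty$. So the term with $w_-$ equals $\la z\psi_n',A\,w_-hz\psi_n\ra$, up to an error that vanishes as $\ell\to\infty$, uniformly in $n$. This tends to zero by induction, the first variable being absorbed in $\mc G_n$.

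Finally, $z$ and $z'$ differ by a product of $S$-matrices. This factor is Lipschitz in $p$, so it commutes with $w_+$ up to $O(1/\ell)$. The term with $w_+$ is then treated in the same way, using $z'$ and $\phi_R$.
\end{proof}

To compare two vacua, we exchange them on a long interval. Local flips of a doubled theory were used by Schlingemann \cite{Sc} to construct kinks.

\begin{prop}\label{unique}
Let $\omega'$ be a state on $\bigcup_I\mc A(I)$ which is normal on each $\mc A(I)$, is invariant under space and time translations, and has positive energy. Then $\omega'$ equals $\omega=\la\Om,\cdot\,\Om\ra$.
\end{prop}

\begin{proof}
We work with the doubled net $\mc A(I)\bar\otimes\mc A(I)$ and the state $\omega_2=\omega\otimes\omega'$. Its GNS vector is $\Om_2$ and its Hamiltonian is $H+H'$, with $H'\ge0$.

Let $\vartheta_n(x)=\vartheta(|x|-n)$, where $\vartheta$ is smooth, equal to $\pi/2$ on $\R_-$ and to $0$ on $[1,\infty)$. Rotate the two copies of $(\vp,\varpi)$ into each other by the angle $\vartheta_n$. On a large circle, the antilinear part of this transformation is a pseudodifferential operator of order $-1$, hence Hilbert--Schmidt. By Shale's theorem \cite{Sh} it is unitarily implemented. Transport the implementer to $\wt W''$ by \eqref{split}, with $I_0$ containing the support of $\vartheta_n$. It then commutes with the auxiliary fields. This gives a local unitary $Y_n$ of the doubled net which implements the rotation.

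Inside $(-n,n)$ we have $Y_n^*(A\otimes1)Y_n=1\otimes A$. There the rotation is the flip composed with the parity $\vp\mapsto-\vp$ on one factor, and this commutes with $\alpha_t$. Put $y_n(t)=Y_n^*\alpha_t(Y_n)$ for $|t|\le1$. Then $\mathrm{Ad}\,y_n(t)$ is trivial at distance more than $4$ from $\pm n$. Near each of these two points it is the translate of a map independent of $n$.

Fix a large $n_0$. Apply \eqref{split} to both copies, with $[n_0-8,n_0+8]\subset I_0\Subset I_1\subset\R_+$. The automorphism $\mathrm{Ad}\,y_{n_0}(t)$ changes an operator $\wh W(w)$ only by a factor localised near $-n_0$, and so does its inverse. It therefore preserves $\wh W''$. By irreducibility, this algebra is the commutant of the type I factor $\wt W''$. Hence
\[
y_{n_0}(t)=y^+_ty^-_t,\qquad y_t^+\in\wt W'',\quad y_t^-\in\wh W''.
\]
The unitary $y_t^+$ commutes with $\wh W$ and with the $\wt W(w)$ supported outside $I_0$, hence with the auxiliary fields. So $y_t^\pm$ belong to a fixed local algebra of the doubled net. They implement the two pieces of the automorphism near $\pm n_0$. As $y_{n_0}(t)\to1$ strongly when $t\to0$, the phases can be chosen so that $y_t^\pm\to1$ strongly.

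By irreducibility again, for $n\ge n_0$ there are phases $\varkappa_n(t)$ with
\[
y_n(t)=\varkappa_n(t)\,\ms T_{n-n_0}(y_t^+)\,\ms T_{n_0-n}(y_t^-).
\]
Since $\omega_2$ is translation invariant and locally normal, $\bar\varkappa_n(t)\,\omega_2(y_n(t))\to1$ as $t\to0$, uniformly in $n$. Next, $Y_n\alpha_t(Y_n^*)=Y_ny_n(t)^*Y_n^*$. For large $n$ this is $\bar\varkappa_n(t)$ times a product of translates of two $n$-independent local unitaries, which tend to $1$. Therefore
\[
\omega_2\big(Y_n^*\alpha_t(Y_n)\big)\;\omega_2\big(Y_n\alpha_t(Y_n^*)\big)\longrightarrow1\qquad\text{as }t\to0,\text{ uniformly in large }n .
\]
The two factors are the characteristic functions of the energy distributions of $Y_n\Om_2$ and $Y_n^*\Om_2$. So the convolutions of these distributions form a tight family. Both distributions are supported in $[0,\infty)$, so each family is tight. In particular, the distribution of $H$ in $Y_n\Om_2$ is tight.

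Let $A$ be local with $\omega(A)=0$. For large $n$ and $0\le x\le n/2$, the expectation of $\ms T_x(A)\otimes1$ in $Y_n\Om_2$ equals $\omega'(A)$. Its average over $x$ tends to zero, by tightness and Lemma \ref{average}. Thus $\omega'(A)=0$.
\end{proof}

\subsection{Local compactness}

Let $\omega^L=\la\Om_L,\iota_L(\cdot)\Om_L\ra$.

\begin{lemma}\label{compact}
For $f\in C_c^\infty(\R)$, every moment of $\vp_t(f)$ under $\nu_L$ stays bounded as $L\to\infty$. For each $I$, the states $\omega^L$ with $L$ large form a norm precompact subset of the predual of $\mc A(I)$.
\end{lemma}

\begin{proof}
Take the vacuum of the free field of mass one as a trial state. Its free energy is $O(L)$, and so is its potential energy by \eqref{Fatou}. Hence $H_0[\Om_L]\le E_L\le CL$. By rotation invariance and \eqref{freesq}, $(\mc S(\eta)+\bar{\mc S}(\eta))[\Om_L]$ is bounded for each fixed $\eta$.

The measure $\nu_L$ is a limit of even log-concave perturbations of the free field, since the regularised potential is convex. So it is log-concave, and it satisfies the Brascamp--Lieb inequality \cite{BL}. That is, the variance of the field tested against a distribution of total mass zero is at most its free value. For a fixed test distribution of finite energy, this value is bounded in $L$. It remains to control one local average.

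Place $n\ge L/4$ disjoint unit discs, which are rotations of each other, in $(0,3)\times\T_L$. Let $h_i$ be the harmonic extension of the field into the $i$-th disc $B_i$. Let $\mc Z_i\le1$ be the free expectation of $e^{-\mu(M_++M_-)(B_i)}$, conditionally on the field outside the discs. By the Markov property of the free field, and since $e^{-3H_0}$ is a contraction,
\[
\int\prod_i\mc Z_i^{-1}\,d\nu_L\le e^{3E_L}.
\]
Jensen's inequality gives $\int(-\ln\mc Z_1)\,d\nu_L\le3E_L/n\le C$. The chaos has finite negative moments \cite{RV}. Hence $\mc Z_1\le Ce^{-g\min|h_1|}$, where the minimum is over the concentric disc of radius $\frac12$.

By the Brascamp--Lieb inequality, the oscillation of $h_1$ on that disc has a bounded second moment. So does the difference between $\vp_t(f)$ and $\int f$ times the central value of $h_1$. Thus $\int|\vp_t(f)|\,d\nu_L\le C$. All moments of a log-concave variable are controlled by the first one, which proves the first claim.

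Finally, apply \eqref{Etilde} with $\mf F_L$ in place of $\mc H$ and with a fixed auxiliary circle. It represents $\omega^L$ on $\mc A(I)$ by a density matrix on a fixed Fock space, with bounded expectation of $\mc E$. As $\mc E$ has compact resolvent, these density matrices are precompact in trace norm.
\end{proof}

\subsection{Proof of Theorem \ref{main} iii)}

By Lemma \ref{compact}, every sequence $L\to\infty$ has a subsequence along which $\omega^L$ converges, on every $\mc A(I)$, to a locally normal state $\omega'$. This state is invariant under space translations. By Proposition \ref{dynamics} it is invariant under $\alpha_t$. The functions $t\mapsto\omega'(A^*\alpha_t(A))$ are continuous, and they are pointwise limits of Fourier transforms of positive measures on $[0,\infty)$. So $\omega'$ has positive energy. By Proposition \ref{unique}, $\omega'=\omega$. Thus $\omega^L\to\omega$.

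Let $A_j=G_j(\vp(f_j))$, with $G_j$ bounded and $f_j$ real. The functions
\[
\big\la\Om_L,\iota_L(A_1)e^{iz_1(H_L-E_L)}\iota_L(A_2)\cdots e^{iz_{k-1}(H_L-E_L)}\iota_L(A_k)\Om_L\big\ra
\]
are holomorphic for $\Im z_j>0$ and uniformly bounded. By Proposition \ref{dynamics}, their values at real points converge to those of the bootstrap theory. By Poisson's formula, so do their values at $z_j=i(t_{j+1}-t_j)$. These values are $\int\prod_jG_j(\vp_{t_j}(f_j))\,d\nu_L$.

The moment bounds of Lemma \ref{compact} now give convergence in law. Together with the boundedness of $\vp(f)e^{-\tau H}$, they allow us to let $G_j$ tend to the identity function. This proves \eqref{limit} for $\mu=\lambda\ms w$.

Let $C_g$ be the value of $\lambda\ms w$ at $m=1$. Dividing all lengths by $m$ turns the bootstrap theory of mass $1$ into that of mass $m$. It multiplies the parameter $\mu$ of the measure by $m^{2+g^2/4\pi}$. This completes the proof. \qed

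\section*{Conclusion}

Throughout the subcritical range, the infinite volume limit of the Sinh-Gordon path integral exists and is the Wightman theory given by the bootstrap. The form factors of $\Psi$ are invariant under $g\mapsto8\pi/g$. So this gives a path integral for every bootstrap theory except the self-dual one.

Three questions are not settled here. At $g^2=8\pi$ the chaos is critical and $\delta(g)=1$, and only part i) of Theorem \ref{main} is proved. The constant $C_g$ is shown to exist but is not computed; a conjectured value is recalled in \cite{ABBD}. Finally, our series are summed over the numbers of intermediate particles. The conjecture of \cite{KS2} asks for absolute convergence of a finer decomposition, for all $p$-functions. We neither need nor prove that statement.

\appendix
\section{Weyl invariant form domains}

The truncation used below is adapted from R\"ockner and Zhang \cite{RZ}.

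\begin{lemma}\label{dense}
Let $\mf K$ be a separable Hilbert space, and let $\mc Q\subset\DD\otimes\mf K$ be dense in $L^2(\gamma_L;\mf K)$. Assume that $\mc Q$ is complete for $\mc E+\mf v$, where $\mf v\ge0$ is a form invariant under all $e^{i\vp(f)}$. Assume also that the Weyl operators act on $\mc Q$, with norm at most $Ce^{C|w|}$ on each finite dimensional space of data $w$.
\begin{enumerate}
\item[i)] The bounded elements are dense in $\mc Q$.
\item[ii)] If $\mf v[\psi]\le C\|\psi\|_\infty^2$ on $\mc Q$, then $\mc Q$ contains the constant functions and $\mathrm{Cyl}\odot\mf K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Weyl groups are weakly, hence strongly, continuous on $\mc Q$. So $\mc Q$ is stable under their averages, and in particular under multiplication by $G\in\mathrm{Cyl}$. By the spectral theorem, $\mf v[G\psi]\le\|G\|_\infty^2\mf v[\psi]$.

i) Let $\psi\in\mc Q$. Averaging over small shifts gives $\psi_n\to\psi$ in $\mc Q$, with $\psi_n$ smooth in $q_0,\dots,q_n$. Let $\varrho_n^2$ be the conditional expectation of $|\psi_n|^2$ given these variables. Then $\int|\nabla\varrho_n|^2\le\int|\nabla\psi_n|^2$. For $\ell>0$ put $G_n=(1+\varrho_n^2/\ell)^{-1/2}$. We have
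\[
\int|\psi_n|^2|\nabla G_n|^2d\gamma_L=\int\varrho_n^2|\nabla G_n|^2d\gamma_L\le\int|\nabla\varrho_n|^2d\gamma_L .
\]
Multiply $G_n$ by a slowly varying cutoff, so that it lies in $\mathrm{Cyl}$. The functions $G_n\psi_n$ are then bounded in $\mc Q$, uniformly in $n$ and $\ell$. They converge in $L^2$ to the bounded function $\psi(1+|\psi|^2/\ell)^{-1/2}$, which therefore lies in $\mc Q$. As $\ell\to\infty$, this function converges to $\psi$ weakly in $\mc Q$.

ii) Let $\psi\in\mc Q$ be bounded, and let $\psi^{(n)}$ be its Gaussian integral over $q_0,\dots,q_n$. This operation is a Gaussian average of Weyl operators, so $\psi^{(n)}\in\mc Q$. It increases neither $\mc E$ nor the supremum norm. Hence $\psi^{(n)}$ is bounded in $\mc Q$, and its limit $\int\psi\,d\gamma_L$ lies in $\mc Q$. By i), the constants obtained in this way are dense in $\mf K$. So all constants lie in $\mc Q$, and so do their products with $\mathrm{Cyl}$.
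\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau, B.~Dagallier, \emph{Log-Sobolev inequality for the sinh-Gordon model}, arXiv:2609.28091.

\bibitem{ABHZ} O.~Abdelghani, R.~Bauerschmidt, M.~Hofstetter, O.~Zeitouni, \emph{Mass gap for the hierarchical sinh-Gordon model}, arXiv:2609.17461.

\bibitem{BK} H.~Babujian, M.~Karowski, \emph{Sine-Gordon breather form factors and quantum field equations}, J. Phys. A \textbf{35} (2002), 9081--9104.

\bibitem{BC} H.~Bostelmann, D.~Cadamuro, \emph{Characterization of local observables in integrable quantum field theories}, Comm. Math. Phys. \textbf{337} (2015), 1199--1240.

\bibitem{BL} H.J.~Brascamp, E.H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{BR} O.~Bratteli, D.W.~Robinson, \emph{Operator algebras and quantum statistical mechanics 2}, 2nd ed., Springer, 1997.

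\bibitem{BrL} V.~Brazhnikov, S.~Lukyanov, \emph{Angular quantization and form factors in massive integrable models}, Nucl. Phys. B \textbf{512} (1998), 616--636.

\bibitem{Bu} D.~Buchholz, \emph{Harmonic analysis of local operators}, Comm. Math. Phys. \textbf{129} (1990), 631--641.

\bibitem{BuL} D.~Buchholz, G.~Lechner, \emph{Modular nuclearity and localization}, Ann. Henri Poincar\'e \textbf{5} (2004), 1065--1080.

\bibitem{CF} Z.-Q.~Chen, M.~Fukushima, \emph{Symmetric Markov processes, time change, and boundary theory}, Princeton University Press, 2012.

\bibitem{DSC} G.~Delfino, P.~Simonetti, J.L.~Cardy, \emph{Asymptotic factorisation of form factors in two-dimensional quantum field theory}, Phys. Lett. B \textbf{387} (1996), 327--333.

\bibitem{FE} C.J.~Fewster, S.P.~Eveson, \emph{Bounds on negative energy densities in flat spacetime}, Phys. Rev. D \textbf{58} (1998), 084010.

\bibitem{FH} K.~Fredenhagen, J.~Hertel, \emph{Local algebras of observables and pointlike localized fields}, Comm. Math. Phys. \textbf{80} (1981), 555--561.

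\bibitem{FMS} A.~Fring, G.~Mussardo, P.~Simonetti, \emph{Form factors for integrable Lagrangian field theories, the sinh-Gordon model}, Nucl. Phys. B \textbf{393} (1993), 413--441.

\bibitem{Fr} J.~Fr\"ohlich, \emph{Application of commutator theorems to the integration of representations of Lie algebras and commutation relations}, Comm. Math. Phys. \textbf{54} (1977), 135--150.

\bibitem{GJ} J.~Glimm, A.~Jaffe, \emph{The $\lambda(\varphi^4)_2$ quantum field theory without cutoffs. III. The physical vacuum}, Acta Math. \textbf{125} (1970), 203--267.

\bibitem{GGV} C.~Guillarmou, T.S.~Gunaratnam, V.~Vargas, \emph{2d Sinh-Gordon model on the infinite cylinder}, arXiv:2405.04076.

\bibitem{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, V.~Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. \textbf{233} (2024), 33--194.

\bibitem{KM} A.~Koubek, G.~Mussardo, \emph{On the operator content of the sinh-Gordon model}, Phys. Lett. B \textbf{311} (1993), 193--201.

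\bibitem{Ko} K.K.~Kozlowski, \emph{On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions}, Invent. Math. \textbf{233} (2023), 725--827.

\bibitem{KS1} K.K.~Kozlowski, A.~Simon, \emph{On multipoint correlation functions in the Sinh-Gordon 1+1 dimensional quantum field theory}, arXiv:2502.03894.

\bibitem{KS2} K.K.~Kozlowski, A.~Simon, \emph{Wightman axiomatics of the bootstrap construction of the 1+1 dimensional Sinh-Gordon model}, arXiv preprint, November 2025.

\bibitem{Le} G.~Lechner, \emph{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. \textbf{277} (2008), 821--860.

\bibitem{Lu} S.~Lukyanov, \emph{Free field representation for massive integrable models}, Comm. Math. Phys. \textbf{167} (1995), 183--226.

\bibitem{MR} Z.-M.~Ma, M.~R\"ockner, \emph{Introduction to the theory of (non-symmetric) Dirichlet forms}, Springer, 1992.

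\bibitem{RV} R.~Rhodes, V.~Vargas, \emph{Gaussian multiplicative chaos and applications: a review}, Probab. Surv. \textbf{11} (2014), 315--392.

\bibitem{RZ} M.~R\"ockner, T.-S.~Zhang, \emph{Uniqueness of generalized Schr\"odinger operators and applications}, J. Funct. Anal. \textbf{105} (1992), 187--231; Part II, \textbf{119} (1994), 455--467.

\bibitem{Sc} D.~Schlingemann, \emph{Kink states in $P(\phi)_2$-models (an algebraic approach)}, arXiv:hep-th/9604075.

\bibitem{Sh} D.~Shale, \emph{Linear symmetries of free boson fields}, Trans. Amer. Math. Soc. \textbf{103} (1962), 149--167.

\bibitem{Sm} F.A.~Smirnov, \emph{Form factors in completely integrable models of quantum field theory}, World Scientific, 1992.

\end{thebibliography}
\end{document}
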